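\documentclass[11pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HS}{\mathcal L_2}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\e}{\epsilon}

\title{A short proof of pathwise uniqueness for stochastic reaction-diffusion equations with an irregular drift component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Cerrai, Da Prato and Flandoli on pathwise uniqueness for reaction-diffusion equations with space-time white noise and a drift that is H\"older continuous in the supremum norm. No Kolmogorov equation is solved. The proof rests on one gradient inequality for the Ornstein--Uhlenbeck semigroup, two applications of It\^o's formula and Gronwall's lemma. It uses only that the drift is Borel and bounded on bounded sets, and it applies to every initial condition.
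\end{abstract}

We give a new proof of pathwise uniqueness for the equation
\begin{equation}\label{eq}
\left\{\begin{array}{l}
dY(t)=[AY(t)+F(Y(t))+B(Y(t))]\,dt+dw(t),\\[2mm]
Y(0)=x\in E.
\end{array}\right.
\end{equation}
The operator $A$ is the second derivative on $[0,1]$. The state space is $E=C_0([0,1])$ for Dirichlet boundary conditions and $E=C([0,1])$ for Neumann conditions, and $w$ is a cylindrical Wiener process in $H=L^2(0,1)$. Cerrai, Da Prato and Flandoli \cite{CDF} proved pathwise uniqueness when $F$ is a dissipative reaction term of polynomial growth and $B:E\to E$ is bounded and H\"older continuous, with a further condition on the spatial regularity of $B(y)$.

In finite dimensions, results of this kind go back to Zvonkin \cite{Z} and Veretennikov \cite{V}. For heat equations whose drift acts pointwise, see Gy\"ongy and Pardoux \cite{GP}. In Hilbert spaces, H\"older drifts were treated by Da Prato and Flandoli \cite{DF} and Dini drifts by Wang \cite{W}. Recent extensions are \cite{ABOS}, \cite{LYL} and \cite{ABGS}, the last of which replaces the Kolmogorov equation by L\^e's stochastic sewing \cite{L}. These Hilbert space theorems require continuity of the drift in a Hilbert norm and do not cover Example \ref{ex1} below. Measurable drifts are allowed in \cite{DFPR,DFPR2,DFRV}, but only for almost every initial condition. The only earlier proof of the theorem of \cite{CDF} that we know is the original one.

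That proof solves a vector-valued Kolmogorov equation on $E$. It needs three derivatives of the reaction-diffusion flow, Schauder and trace estimates, the continuity method, an It\^o formula in $E$ with a double approximation, and factorization estimates. None of these is used here. Given two solutions $Y_1,Y_2$, suitably stopped, we estimate the single quantity
\[
N(t)=\sup_{|\varphi|\le 1}\E\left|\int_0^t\big[\varphi_s(Y_1(s))-\varphi_s(Y_2(s))\big]\,ds\right|^2,
\]
where $\varphi$ runs over all Borel functions with values in any separable Hilbert space. We expand the integral twice by It\^o's formula, using only the semigroup of the linear equation. Every term containing the drift is again of the form measured by $N(t)$, with a small $\varphi$, and is absorbed in the left-hand side. This is why no regularity of the drift is needed. What remains is a double stochastic integral whose integrand is Lipschitz up to a logarithm, and Gronwall's lemma gives $N=0$.

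Several ingredients are borrowed. The first expansion is the It\^o--Tanaka trick of \cite{FGP,DF}, here for the linear equation. Iterating It\^o's formula is an idea of Veretennikov and Krylov \cite{VK}, and time integrals of differences of bounded Borel functions are central in Davie's work \cite{D}. Formula \eqref{bel} is the Gaussian case of the Bismut--Elworthy--Li formula \cite{EL}, and the splitting \eqref{split} is standard (see for instance \cite[Lemma 2.3]{LYL}). Step 1 of the main proof is a form of the dilation argument of Hausenblas and Seidler \cite{HSe}, and Step 4 is Osgood's argument. What appears to be new is the choice of $N$ and the fact that the estimate closes after the second expansion.

\subsection{Examples}

Our only assumption, Hypothesis \ref{H} in Section \ref{s3}, is that $F+B:E\to H$ is Borel and bounded on bounded sets.

\begin{Example}\label{ex1}
In \cite{CDF}, $F(y)(\xi)=f(\xi,y(\xi))$ with $f$ continuous on $[0,1]\times\R$, and $B\in C_b^\alpha(E,E)$. Then $F+B:E\to H$ is continuous and bounded on bounded sets. Hence Theorem \ref{main} contains the main theorem of \cite{CDF}, and the remaining conditions in Hypotheses 1 and 2 of that paper are not needed for uniqueness. The motivating examples there are
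\[
B(y)(\xi)=b(y(\xi_0))\,g(\xi),\qquad B(y)(\xi)=b\Big(\max_{\zeta\in[0,\xi]}y(\zeta)\Big),
\]
with $b$ and $g$ bounded and H\"older continuous.
\end{Example}

\begin{Example}
The same two formulas are admissible for any $g\in H$ and any locally bounded Borel function $b$, for instance $b=\mathrm{sign}$.
\end{Example}

\subsection{Notations}

We fix $T>0$ and a filtered probability space, satisfying the usual conditions, on which $w$ is a cylindrical Wiener process. We regard $A$ as a self-adjoint operator in $H$, with an orthonormal basis $(e_k)$ such that $Ae_k=-\alpha_ke_k$ and $\alpha_k\ge0$. The stochastic convolution $W_A(t)=\int_0^te^{(t-s)A}dw(s)$ has continuous paths \cite[Chapter 5]{DZ}.

The letter $K$ stands for an arbitrary real separable Hilbert space. Complex Hilbert spaces are regarded as real ones. The Hilbert--Schmidt operators from $H$ to $K$ form a separable Hilbert space $\HS(H,K)$, so every statement about $K$ applies to it as well. All Hilbert norms are written $|\cdot|$. In particular, \emph{derivatives are always measured in the Hilbert--Schmidt norm}.

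We write $B_b(H,K)$ for the bounded Borel maps from $H$ to $K$, $\|\varphi\|_\infty$ for the supremum of $|\varphi|$, and $[\varphi]_{\Lip}$ for the Lipschitz constant. A \emph{family} $\varphi=(\varphi_r)$ is a bounded Borel map $(r,y)\mapsto\varphi_r(y)\in K$, where $y\in H$ and $r$ lies in an interval.

\section{The vectorial Ornstein--Uhlenbeck semigroup}

The transition semigroup of the linear equation is
\[
R_t\varphi(y)=\E\,\varphi\big(e^{tA}y+W_A(t)\big),\qquad \varphi\in B_b(H,K),\quad y\in H,\quad t\ge0.
\]

\begin{Lemma}\label{l1}
For $\varphi\in B_b(H,K)$ and $t>0$, the map $R_t\varphi$ is G\^ateaux differentiable, $DR_t\varphi\in B_b(H,\HS(H,K))$, and
\begin{equation}\label{bessel}
|DR_t\varphi(y)|^2\le t^{-1}R_t(|\varphi|^2)(y),\qquad y\in H.
\end{equation}
In particular,
\begin{equation}\label{grad}
[R_t\varphi]_{\Lip}\le\|DR_t\varphi\|_\infty\le t^{-1/2}\|\varphi\|_\infty.
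\end{equation}
\end{Lemma}

\begin{proof}
For $v\in H$ let $\gamma(v)=t^{-1}\int_0^t\langle e^{sA}v,dw(s)\rangle$. Adding $t^{-1}\int_0^\cdot e^{sA}v\,ds$ to $w$ adds $e^{tA}v$ to $W_A(t)$. So, by the Cameron--Martin formula,
\[
R_t\varphi(y+\e v)=\E\Big[\varphi\big(e^{tA}y+W_A(t)\big)\exp\Big(\e\gamma(v)-\tfrac{\e^2}2\,\E\gamma(v)^2\Big)\Big].
\]
Differentiating at $\e=0$ gives
\begin{equation}\label{bel}
DR_t\varphi(y)v=\E\big[\varphi\big(e^{tA}y+W_A(t)\big)\gamma(v)\big].
\end{equation}
The variables $\gamma(e_k)$ are orthogonal in $L^2(\Omega)$ and $\E\gamma(e_k)^2\le1/t$. Bessel's inequality, applied to each coordinate of $\varphi$ in an orthonormal basis of $K$ and summed over the coordinates, gives \eqref{bessel}.
\end{proof}

Formula \eqref{bel} also shows that, for a family $\varphi$, the derivative $DR_t\varphi_r(y)$ is Borel in $(t,r,y)$. All the other bounds we need follow by iterating \eqref{grad}.

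\begin{Lemma}\label{l2}
Let $0\le\ell\le1$, let $\varphi$ be a family with $\|\varphi\|_\infty\le1$, and set $V(y)=\int_0^\ell DR_r\varphi_r(y)\,dr$. Then, for every $h>0$,
\[
\|V\|_\infty\le2\sqrt\ell,\qquad \|DR_hV\|_\infty\le8\,h^{-1/4},\qquad [DR_hV]_{\Lip}\le4\pi\,h^{-1/2}.
\]
\end{Lemma}

\begin{proof}
The first bound follows from \eqref{grad}. For any $\psi\in B_b(H,K)$, differentiating $R_r\psi(y)=\E\,(R_{r/2}\psi)(e^{rA/2}y+W_A(r/2))$ gives
\begin{equation}\label{split}
DR_r\psi=R_{r/2}\tilde\psi,\qquad \tilde\psi(y):=DR_{r/2}\psi(y)\,e^{rA/2},\qquad \|\tilde\psi\|_\infty\le(r/2)^{-1/2}\|\psi\|_\infty.
\end{equation}
Together with \eqref{grad}, this yields
\begin{equation}\label{lip}
[DR_r\psi]_{\Lip}\le2r^{-1}\|\psi\|_\infty.
\end{equation}
By \eqref{split} with $\psi=\varphi_r$ and the semigroup law, $DR_hV=\int_0^\ell DR_{h+r/2}\tilde\varphi_r\,dr$. We apply \eqref{grad} and \eqref{lip} to the integrand and put $u=r/2$:
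\begin{align*}
\|DR_hV\|_\infty&\le2\int_0^1\frac{du}{\sqrt{(h+u)u}}\le2h^{-1/4}\int_0^1u^{-3/4}\,du=8\,h^{-1/4},\\
[DR_hV]_{\Lip}&\le4\int_0^\infty\frac{du}{(h+u)\sqrt u}=4\pi\,h^{-1/2}.\qedhere
\end{align*}
\end{proof}

\section{Bounded perturbations}

Let $G\in B_b(H,H)$, let $\tau\le T$ be a stopping time, and let $Y$ be a continuous adapted process in $H$ such that, $\Pro$-a.s.,
\begin{equation}\label{local}
Y(t)=e^{tA}x+\int_0^te^{(t-s)A}G(Y(s))\,ds+W_A(t),\qquad 0\le t\le\tau.
\end{equation}
We check that It\^o's formula for $s\mapsto R_{t-s}\varphi(Y(s))$ holds with no regularity of $\varphi$. For an operator-valued map $\Phi$, we write $\Phi\cdot G$ for the map $y\mapsto\Phi(y)G(y)$.

\begin{Lemma}\label{l3}
Let $\varphi\in B_b(H,K)$, $t\in[0,T]$ and $\sigma=t\wedge\tau$. Then $\E\int_0^\sigma|DR_{t-s}\varphi(Y(s))|^2ds<\infty$ and, $\Pro$-a.s.,
\begin{equation}\label{ito}
\begin{split}
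R_{t-\sigma}\varphi(Y(\sigma))=R_t\varphi(x)&+\int_0^\sigma(DR_{t-s}\varphi\cdot G)(Y(s))\,ds\\
&+\int_0^\sigma DR_{t-s}\varphi(Y(s))\,dw(s).
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
First let $\varphi(y)=e^{i\langle y,v\rangle}$ with $v\in H$, and put $v_s=e^{(t-s)A}v$. Then
\[
R_{t-s}\varphi(y)=\exp\Big(i\langle y,v_s\rangle-\frac12\int_s^t|v_r|^2\,dr\Big).
\]
By \eqref{local}, $d\langle Y(s),v_s\rangle=\langle v_s,G(Y(s))\rangle\,ds+\langle v_s,dw(s)\rangle$ on $[0,\sigma]$. So \eqref{ito} is the one-dimensional It\^o formula.

Next, suppose that the lemma holds for uniformly bounded maps $\varphi_n$ converging pointwise to $\varphi$. By \eqref{bessel}, $DR_{t-s}\varphi_n\to DR_{t-s}\varphi$ pointwise for $s<t$, with a bound $c\,(t-s)^{-1/2}$. Hence the first three terms of \eqref{ito} converge boundedly, and so the stochastic integrals converge in $L^2(\Omega;K)$. By the It\^o isometry their integrands converge in $L^2(\Omega\times(0,t);\HS(H,K))$, necessarily to their pointwise limit. Thus the lemma holds for $\varphi$.

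The real trigonometric polynomials form an algebra that contains the constants and generates the Borel $\sigma$-field of $H$. The functional monotone class theorem therefore gives the lemma for $K=\R$, and hence for finite-dimensional $K$. A general $\varphi$ is the bounded pointwise limit of its projections onto finite-dimensional subspaces of $K$.
\end{proof}

\section{Pathwise uniqueness}\label{s3}

We return to equation \eqref{eq}, under the following assumption.

\begin{Hypothesis}\label{H}
The map $F+B:E\to H$ is Borel and bounded on bounded subsets of $E$.
\end{Hypothesis}

\begin{Definition}
A \emph{mild solution} of \eqref{eq} is an adapted process $Y$ with paths in $C([0,T];E)$ such that, $\Pro$-a.s.,
\[
Y(t)=e^{tA}x+\int_0^te^{(t-s)A}(F+B)(Y(s))\,ds+W_A(t),\qquad t\in[0,T].
\]
\end{Definition}

No moments are required, so this class contains the solutions in $L^2(\Omega;C([0,T];E))$ for which uniqueness is proved in \cite{CDF}.

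\begin{Theorem}\label{main}
Assume Hypothesis \ref{H} and let $x\in E$. Any two mild solutions $Y_1,Y_2$ of \eqref{eq}, on the same filtered probability space and with the same noise $w$, are indistinguishable.
\end{Theorem}

\begin{proof}
Fix $n>|x|_E$ and let
\[
\tau=T\wedge\inf\{t:\ |Y_1(t)|_E\vee|Y_2(t)|_E\ge n\}.
\]
Let $G=F+B$ on $\{y\in E:|y|_E\le n\}$ and $G=0$ on the rest of $H$. Since $E$ is separable and continuously embedded in $H$, its Borel subsets are Borel in $H$ \cite[Theorem 15.1]{K}. So $G\in B_b(H,H)$, and both solutions satisfy \eqref{local}. Put $M=\|G\|_\infty$ and $Z=Y_1-Y_2$. Almost surely $\tau=T$ for large $n$, so it suffices to prove that $Z=0$ on $[0,\tau]$.

Suppose that $Z=0$ a.s.\ on $[0,a\wedge\tau]$, as is the case for $a=0$. We show that the same holds with $a$ replaced by $a'=(a+\eta)\wedge T$, where $\eta\in(0,1]$ will depend only on $M$. Finitely many repetitions then prove the theorem.

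For a map $\psi$ on $H$ and for $t\in[a,a']$, define
\[
\Delta_s\psi=I_{\{s\le\tau\}}\big[\psi(Y_1(s))-\psi(Y_2(s))\big],\qquad
N(t)=\sup_{\|\varphi\|_\infty\le1}\E\left|\int_a^t\Delta_s\varphi_s\,ds\right|^2,
\]
the supremum being over families with values in $\ell^2$. Note that $\Delta_s\psi=0$ for $s\le a$. The function $N$ is bounded by $4$, and it is nondecreasing because a family can be extended by zero. Every $K$ embeds isometrically in $\ell^2$, so for every $K$ and every $K$-valued family $\varphi$,
\begin{equation}\label{N}
\E\left|\int_a^t\Delta_s\varphi_s\,ds\right|^2\le\|\varphi\|_\infty^2\,N(t).
\end{equation}
Subtracting the formulas \eqref{ito} for $Y_1$ and $Y_2$ gives, for $r\in[a,a']$ and $\psi\in B_b(H,K)$,
\begin{equation}\label{diff}
\begin{split}
\Delta_r\psi+I_{\{\tau<r\}}\Delta_\tau(R_{r-\tau}\psi)
={}&\int_a^r\Delta_s(DR_{r-s}\psi\cdot G)\,ds\\
&+\int_a^r\Delta_s(DR_{r-s}\psi)\,dw(s).
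\end{split}
\end{equation}

\medskip
\noindent{\it Step 1. $N$ controls $Z$.} We claim that
\begin{equation}\label{Z}
\E\,|Z(t\wedge\tau)|^2\le M^2N(t),\qquad t\in[a,a'].
\end{equation}
The Cauchy distribution $\mu(d\lambda)=d\lambda/(\pi(1+\lambda^2))$ has characteristic function $e^{-|\cdot|}$. Hence $e^{rA}=\int_\R e^{i\lambda rA}\mu(d\lambda)$ for $r\ge0$, as one checks on each $e_k$. With $\sigma=t\wedge\tau$, we get
\[
Z(\sigma)=\int_0^\sigma e^{(\sigma-s)A}\Delta_sG\,ds
=\int_\R e^{i\lambda\sigma A}\left(\int_a^t\Delta_s\big(e^{-i\lambda sA}G\big)\,ds\right)\mu(d\lambda).
\]
The operators $e^{i\lambda rA}$ are unitary on the complexification of $H$. So \eqref{Z} follows from Jensen's inequality and \eqref{N}.

\medskip
\noindent{\it Step 2. First expansion.} Fix $t\in[a,a']$ and a $K$-valued family $\varphi$ with $\|\varphi\|_\infty\le1$. Set
\[
V_s=\int_s^tDR_{r-s}\varphi_r\,dr,\qquad s\in[a,t].
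\]
Lemma \ref{l2} applies to each $V_s$, with $\ell=t-s\le\eta$. We take $\psi=\varphi_r$ in \eqref{diff}, integrate over $r\in[a,t]$ and exchange the integrals:
\begin{align*}
\int_a^t\Delta_r\varphi_r\,dr={}&-\int_a^tI_{\{\tau<r\}}\Delta_\tau(R_{r-\tau}\varphi_r)\,dr\\
&+\int_a^t\Delta_s(V_s\cdot G)\,ds+\int_a^t\Delta_sV_s\,dw(s).
\end{align*}
The stochastic Fubini theorem \cite[Section 4.5]{DZ} allows the exchange for a jointly measurable predictable integrand, provided the $L^2(\Omega)$ norm of the stochastic integral is integrable in $r$. Here that norm is bounded, because the other terms of \eqref{diff} are.

By \eqref{grad}, the first term on the right has norm at most $2\sqrt\eta\,|Z(t\wedge\tau)|$, and we apply \eqref{Z}. To the second we apply \eqref{N}, with $\|V\cdot G\|_\infty\le2\sqrt\eta\,M$. With the It\^o isometry for the third, we obtain
\begin{equation}\label{first}
\E\left|\int_a^t\Delta_r\varphi_r\,dr\right|^2\le24M^2\eta\,N(t)+3\int_a^t\E\,|\Delta_sV_s|^2\,ds.
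\end{equation}

\medskip
\noindent{\it Step 3. Second expansion.} For $a\le u<s\le t$ let $S_{u,s}=DR_{s-u}V_s$. By Lemma \ref{l2},
\begin{equation}\label{S}
\|S_{u,s}\|_\infty\le8\,(s-u)^{-1/4},\qquad[S_{u,s}]_{\Lip}\le4\pi\,(s-u)^{-1/2}.
\end{equation}
We use \eqref{diff} at time $s$ with $\psi=V_s$. The two terms on its left are supported on disjoint events, so $|\Delta_sV_s|$ is at most the norm of the right-hand side. Therefore
\begin{equation}\label{second}
\int_a^t\E\,|\Delta_sV_s|^2\,ds\le2J_1+2J_2,
\end{equation}
where
\[
J_1=\E\int_a^t\left|\int_a^s\Delta_u(S_{u,s}\cdot G)\,du\right|^2ds,\qquad
J_2=\int_a^t\!\int_u^t\E\,|\Delta_uS_{u,s}|^2\,ds\,du.
\]

To bound $J_1$, we make the variable $s$ part of the target space. Define a family $\Psi$ with values in the Hilbert space $L^2(a,t;\HS(H,K))$ by
\[
\Psi_u(y)(s)=I_{\{u<s\}}\,S_{u,s}(y)G(y).
\]
It is Borel because the right-hand side is Borel in $(u,y,s)$. By \eqref{S},
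\[
\|\Psi\|_\infty^2\le64M^2\int_0^\eta h^{-1/2}\,dh=128M^2\sqrt\eta.
\]
Hence \eqref{N} gives
\begin{equation}\label{J1}
J_1=\E\left|\int_a^t\Delta_u\Psi_u\,du\right|^2\le128M^2\sqrt\eta\,N(t).
\end{equation}

To bound $J_2$, we combine \eqref{S} with \eqref{Z}:
\[
\E\,|\Delta_uS_{u,s}|^2\le\min\left\{\frac{256}{\sqrt{s-u}},\ \frac{16\pi^2M^2N(u)}{s-u}\right\}.
\]
Let $\e\in(0,1)$. Using the first bound for $s-u\le\e^2$ and the second for $\e^2<s-u\le1$, we get
\begin{equation}\label{J2}
J_2\le512\,\e+32\pi^2M^2\log(1/\e)\int_a^tN(u)\,du.
\end{equation}

\medskip
\noindent{\it Step 4. Conclusion.} We insert \eqref{second}, \eqref{J1} and \eqref{J2} in \eqref{first} and take the supremum over $\varphi$. For a constant $c\ge1$ depending only on $M$,
\[
N(t)\le c\sqrt\eta\,N(t)+c\,\e+c\log(1/\e)\int_a^tN(u)\,du,\qquad t\in[a,a'],\quad\e\in(0,1).
\]
Choose $\eta=(2c)^{-2}$. The first term on the right is then $N(t)/2$, and $2c\eta\le1/2$. Gronwall's lemma gives
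\[
N(t)\le2c\,\e\,\exp\big(2c\eta\log(1/\e)\big)\le2c\sqrt\e.
\]
Letting $\e\to0$, we find $N=0$ on $[a,a']$. By \eqref{Z} and the continuity of the paths, $Z=0$ a.s.\ on $[0,a'\wedge\tau]$.
\end{proof}

\begin{Remark}
The space $E$ served only to define $\tau$ and $G$. About $A$ we used only that it is diagonal with nonpositive eigenvalues and that $W_A$ is continuous in $H$. With $E=H$, the same proof therefore gives pathwise uniqueness from every $x\in H$ in the setting of \cite{DFPR}, where it was obtained for almost every $x$. We have not found this extension in the literature; the recent accounts \cite{ABGS,ABOS,LYL} report only the almost-everywhere result.
\end{Remark}

\end{document}
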